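\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\numberwithin{equation}{section}
\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{lemma}[theo]{\sc Lemma}
\newtheorem{prop}[theo]{\sc Proposition}
\newtheorem{cor}[theo]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{\sc Remark}

\begin{document}

\title[Parabolic problems with signed measure data]{Uniqueness for degenerate parabolic problems with signed measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $p>2$ and every bounded signed measure in space and time, the evolution $p$-Laplace equation has a unique solution obtained by approximation. This solution depends continuously on the measure under weak convergence, even if positive and negative masses cancel. The same holds for variational operators with continuous coefficients which are homogeneous at infinity. No homogeneity is needed if $p\le4$ or $p>N$.
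\end{abstract}

\maketitle

\section{Introduction and statement of the results}

This paper deals with the nonlinear parabolic problem
\begin{equation}\label{P}
\left\{
\begin{array}{cl}
u_t-\dive a(x,t,\nabla u)=\mu & \mbox{in }\Omega\times(-\infty,T),\\
u=0 & \mbox{on }\partial\Omega\times(0,T)\mbox{, and for }t<0.
\end{array}
\right.
\end{equation}
Here $\Omega\subset\R^N$ is bounded and open, $N\ge2$, and $\mu$ is a bounded signed Radon measure on $\Omega\times[0,T)$. Its part on $\{t=0\}$ is the initial datum. We write $X=(x,t)$. The field $a(X,\xi)$ is $C^1$ in $\xi$, with $a(X,0)=0$ and $D_\xi a$ symmetric, and
\begin{gather}
\alpha(s+|\xi|)^{p-2}I\le D_\xi a(X,\xi)\le\beta(s+|\xi|)^{p-2}I,\label{ell}\\
|D_\xi a(X,\xi)-D_\xi a(X,\xi')|\le\beta(s+|\xi|)^{p-3}|\xi-\xi'|\quad\mbox{if }|\xi-\xi'|<|\xi|/2,\label{lip}\\
|a(X,\xi)-a(X',\xi)|\le\omega(|X-X'|)(1+|\xi|)^{p-1},\label{cont}
\end{gather}
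where $p>2$, $0\le s\le1$, $\alpha,\beta>0$, and $\omega$ is a modulus of continuity. A \emph{tangent field} is a locally uniform limit of $G_j^{1-p}a(X_j,G_j\xi)$, with $G_j\to+\infty$. We assume that
\begin{equation}\label{H}
\begin{gathered}
\mbox{either $p\le4$, or $p>N$, or every tangent field}\\
\mbox{is positively homogeneous of degree $p-1$.}
\end{gathered}
\end{equation}
Thus $a=c(x,t)(s^2+|\xi|^2)^{\frac{p-2}2}\xi$, with $c$ uniformly continuous and between two positive constants, is allowed for all $p>2$ and all $N$. If $N\le4$, then \eqref{H} is no restriction.

Solutions of \eqref{P} were constructed in \cite{BG} and \cite{BDGO} as limits of solutions with bounded data. The question is whether the limit depends on the approximation. For $L^1$ data it does not, because of the $L^1$ contraction. This was proved in \cite{D}, and the same principle gives uniqueness in \cite{BCO} for elliptic problems with degenerate coercivity. It gives no information for singular measures, which are not $L^1$ limits of functions. Uniqueness is known for measures which vanish on sets of zero parabolic capacity (see \cite{DPP}, \cite{PPP}), and for the Barenblatt solution (see \cite{KV}). For general measures, renormalized solutions were introduced in \cite{Pe} and \cite{PP}, but their uniqueness was not obtained.

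The elliptic question, left open in \cite{DMOP}, has recently been settled in \cite{DKM} for asymptotically homogeneous operators, and in \cite{H} for the $p$-Laplacian. Both proofs work with the ratio of two solutions and rely on homogeneity. This is not available for \eqref{P}, even for the $p$-Laplacian, since the two terms of the equation have degrees $1$ and $p-1$.

We say that \emph{$\mu_n$ approximates $\mu$} if the total variations of $\mu_n$ are bounded, $\int\vp\,d\mu_n\to\int\vp\,d\mu$ for every $\vp\in C_c(\Omega\times[0,T))$, and no mass reaches the lateral boundary:
\[
\inf_{K\Subset\Omega}\ \sup_n|\mu_n|\big((\Omega\setminus K)\times[0,T)\big)=0.
\]
We do not require $|\mu_n|$ to converge to $|\mu|$. Our main result is the following.

\begin{theo}\label{main}
Assume \eqref{ell}--\eqref{H}. For every $\mu$ there is a distributional solution $\cS(\mu)$ of \eqref{P} with the following property. If $f_n\in L^\infty$ approximates $\mu$, then the weak solutions with data $f_n$ converge to $\cS(\mu)$ in $L^q(0,T;W^{1,q}_0(\Omega))$, for $1\le q<p-\frac N{N+1}$. Moreover, $\cS(\mu_n)\to\cS(\mu)$ in the same spaces whenever the measures $\mu_n$ approximate $\mu$, and
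\begin{equation}\label{contr}
\int_\Omega(\cS(\mu)-\cS(\mu'))^+(t)\le(\mu-\mu')^+(\Omega\times[0,t])\quad\mbox{for a.e. }t.
\end{equation}
\end{theo}

Let $Pu=u_t-\dive a(X,\nabla u)$ and $T_k(r)=\max(-k,\min(r,k))$. We also obtain uniqueness for renormalized solutions defined, as in \cite{PPP} and \cite{PP}, through the equations of their truncations.

\begin{cor}\label{ren}
Let $u$ be integrable and zero for $t<0$, with $T_k(u)\in L^p(0,T;W^{1,p}_0(\Omega))$ for all $k$. If $PT_k(u)$, $k\in\mathbb N$, are measures which approximate $\mu$, then $u=\cS(\mu)$.
\end{cor}

Both statements follow from a local Kato inequality. Let $\sigma\ge0$ be a Radon measure on an open subset of $\R^{N+1}$. We write $u\in\cA(\sigma)$ if $u,\nabla u\in L^{p-1}_{\rm loc}$, $\nabla T_k(u)\in L^p_{\rm loc}$ for all $k$, and
\[
P\max(u,c)\le\sigma,\qquad P\min(u,c)\ge-\sigma\qquad\mbox{for all }c\in\R.
\]
In particular $|Pu|\le\sigma$. Given two functions $u$ and $v$, we always set
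\[
w=u-v,\quad b=a(X,\nabla u)-a(X,\nabla v),\quad LS(w)=\partial_tS(w)-\dive(S'(w)b).
\]

\begin{theo}\label{kato}
Assume \eqref{ell}--\eqref{H}. If $u,v\in\cA(\sigma)$ and $Pu=Pv$, then $Lw^+\le0$.
\end{theo}

The proof is by contradiction. After the estimates of Section 2, two blow-ups produce in Section 3 a pair of entire supersolutions such that $w^+$ and $w^-$ have the same source but exchange no mass. In Section 4, which is the core of the paper, we show that $u$ cannot fall below a previous lower bound on the interface between the two signs. Large values of $u$ therefore persist for all later times. This yields a function of $x$ alone, with which we reach a contradiction in Section 5. The results above are deduced in Section 6.

Several tools come from earlier work. Comparison and decay of oscillations are used as in \cite{KM}, and the cut-off in Lemma \ref{calc} follows \cite{DMOP}. Selection of radii and rescaling at singular points appear in \cite{DKM} and \cite{H}, and \eqref{picone} is a parabolic version of their ratio estimate. Second derivatives were used to control a degenerate linearized operator in \cite{DS}.

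\begin{rem}
We do not treat measurable coefficients, fields depending on $u$, or nonsymmetric $D_\xi a$. Symmetry is essential only in Proposition \ref{pers}, and \eqref{H} is needed only for Theorem \ref{nonex}. We do not know whether \eqref{H} can be dropped.
\end{rem}

\section{Local estimates}

With $\gamma=s+|\nabla u|+|\nabla v|$, assumption \eqref{ell} gives
\[
|b|\le C\gamma^{p-2}|\nabla w|,\qquad b\cdot\nabla w\ge C^{-1}\gamma^{p-2}|\nabla w|^2\ge C^{-1}|\nabla w|^p.
\]
The letter $\kappa$ denotes positive exponents which may change from line to line. We use the cylinders
\[
Q^k_r(X)=B_r(x)\times(t-k^{2-p}r^p,t+k^{2-p}r^p).
\]
For fixed $k$ they are the balls of a metric, so that Vitali's covering lemma applies. We write $Q=Q^1_1(0)$ and $\lambda Q=B_\lambda\times(-\lambda,\lambda)$, and we fix $0\le\eta\in C_c^\infty(\frac13Q)$ with $\eta=1$ on $\frac14Q$. A bar denotes the mean value on the cylinder under consideration. By $\osc(Q')$ we denote the larger of the $L^{p-1}$ averages of $u-\bar u$ and $v-\bar v$ on $Q'$.

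To \emph{rescale} $Q^k_r(X)$ means to map it affinely onto $Q$, to divide $u$ and $v$ by $k$, and to divide the images of measures by $kr^N$. The field becomes $G^{1-p}a(\cdot,G\xi)$, with $G=k/r$. It satisfies \eqref{ell}--\eqref{cont} if $r\le1\le k$. A \emph{model field} is a field independent of $X$ with $s=0$. Tangent fields are model fields, and the class of model fields is compact and invariant under all rescalings.

We will use the following facts. The bounds depend only on $N,p,\alpha,\beta$, the cylinders involved, and the $L^{p-1}$ norm of the function.
\begin{enumerate}
\item[(F1)] Weak solutions of $Ph=0$ are locally bounded and H\"older continuous, and nonnegative weak subsolutions are locally bounded \cite[Chapters III and V]{DB}.
\item[(F2)] For model fields, $\nabla h$ is locally bounded and H\"older continuous (\cite[Chapter IX]{DB}, \cite[Section 3]{KM}). Nonnegative subsolutions which tend to zero in $L^{p-1}$ do so locally uniformly, by De Giorgi's lemma.
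\item[(F3)] For a model field, call $u$ a \emph{supersolution} if it is locally bounded from below and all $\min(u,c)$ are weak supersolutions. Then $u$ has a lower semicontinuous representative, equal at every point to its essential lower limit from earlier times \cite{Li}. We always use this representative.
\item[(F4)] Let $u\ge0$ be a supersolution in $\R^{N+1}$. If $u(x,t)>0$, then $u(x,t')>0$ for $t'>t$, and $u>0$ on any given ball at all large times.
\end{enumerate}
Fact (F4) follows by comparison with translates of
\[
A\varrho^{-n}\big(1-|x|^2/\varrho^2\big)_+^{\frac{p-1}{p-2}},\qquad\varrho'(t)=\eps A^{p-2}\varrho^{1-p-n(p-2)}.
\]
By \eqref{ell}, this is a subsolution if first $\eps$ is chosen small and then $n$ large.

Every $u\in\cA(\sigma)$ is locally the limit in $L^{p-1}$, together with its gradient, of weak solutions with bounded data $f_n$ such that $\limsup|f_n|\le7\sigma$ weakly. Indeed,
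\[
PT_k(u)=P\max(u,-k)+P\min(u,k)-Pu,
\]
and $\nu\le\sigma$ implies $|\nu|\le2\sigma-\nu$. Hence $\limsup_k|PT_k(u)|\le7\sigma$. A mollification of $T_k(u)$ solves the equation with the mollified datum, up to the divergence of a field which is small in $L^{p'}$. Removing this field, with the same parabolic boundary values, changes the solution little in energy.

\begin{lemma}\label{comp}
Let $u,v\in\cA(\sigma)$ in $Q$, with $\osc(Q)\le C_0$ and $m=\sigma(Q)\le C_0$. Then $u=h+y$ and $v=h'+y'$ in $\frac34Q$, where $h,h'$ are weak solutions of $Ph=0$. For $k>0$,
\begin{equation}\label{y1}
\begin{gathered}
\sup_t\int|y|\le Cm,\qquad\|y\|_{p-1}\le Cm^\kappa,\\
\int_{\{|y|<k\}}(|\nabla h|+|\nabla y|)^{p-2}|\nabla y|^2\le Cmk,
\end{gathered}
\end{equation}
and the same holds for $h',y'$. If $z=|y|+|y'|$ and $d=|\nabla y|+|\nabla y'|$, then
\begin{equation}\label{y2}
|\{z>k\}|\le Cm^{1+\frac pN}k^{1-p-\frac pN},\qquad\int_{\{z>k\}}d^{p-1}\le Cm^{1+\frac1N}k^{-\frac1N}.
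\end{equation}
Finally, for $k\ge C$,
\begin{equation}\label{loc}
\int_{\frac12Q\cap\{|w-\bar w|>k\}}\big(|w-\bar w|+|b|\big)\le Ck^{-\frac1N}m.
\end{equation}
\end{lemma}

\begin{lemma}\label{cpt}
Let $u_n\in\cA(\sigma_n)$ for fields $a_n$ satisfying \eqref{ell}--\eqref{cont} uniformly. Suppose that $a_n\to a$ locally uniformly, $\sigma_n\rightharpoonup\sigma$, and $u_n$ is bounded in $L^{p-1}_{\rm loc}$. Then a subsequence converges, together with its gradient, a.e. and in $L^q_{\rm loc}$ for $q<p-\frac N{N+1}$, to some $u\in\cA(\sigma)$. Locally, $\int|\nabla T_k(u_n)|^p\le Ck$ for $k\ge1$.
\end{lemma}

\begin{proof}[Proof of both lemmas]
We first consider weak solutions with bounded data. Let $h$ and $h'$ have the parabolic boundary values of $u$ and $v$ on $\frac34Q$. The test function $T_k(y)$ gives the first and the last inequality of \eqref{y1}. By the parabolic Sobolev inequality, $\int|T_k(y)|^{p+p/N}\le Cm^{1+p/N}k$. This bounds $|\{z>k\}|$ and $\|y\|_{p-1}$. H\"older's inequality on the sets $\{2^jk<z\le2^{j+1}k\}$ completes \eqref{y2}, and also bounds $\nabla y$ in $L^q$.

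By (F1), $h-\bar u$ and $h'-\bar v$ are locally bounded. Let $\zeta$ be a cut-off function equal to $1$ on $\frac12Q$. Let $\phi\ge0$ be smooth, zero on $[-\frac12,\frac12]$ and one outside $(-1,1)$. We differentiate in time
\[
\int\big[(h-\bar u)^2+(h'-\bar v)^2\big]\phi(y)^p\zeta^p,
\]
using the equations for $h$, $h'$ and $y$. Put $g=1+|\nabla h|+|\nabla h'|$. The flux of $y$ is at most $C(g^{p-2}|\nabla y|+|\nabla y|^{p-1})$, so that Young's inequality gives
\[
\int g^p\phi(y)^p\zeta^p\le C\Big(m+|\{|y|>\tfrac12\}|+\int_{\{|y|<1\}}|\nabla y|^p\Big)\le Cm.
\]
The same is true with $y'$. Since $|b|\le C(g+d)^{p-1}$ and $|w-\bar w|\le z+C$, \eqref{loc} follows from \eqref{y2} and H\"older's inequality.

These estimates, on small cylinders, give the bounds needed in Lemma \ref{cpt}. The Aubin--Simon lemma gives $u_n\to u$. The convergence of the gradients is as in \cite{BDGO}; we recall the argument. Let $H$ be a smooth truncation. The equations for $H(u_n)$ and their weak limit have fluxes bounded in $L^{p'}$ and bounded measures as data. Test their difference with $\zeta T_\delta(H(u_n)-H(u))$. Since $H'(u_n)a_n(X,\nabla T_k(u))$ converges strongly in $L^{p'}$, we find
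\[
\limsup_n\int_{\{|H(u_n)-H(u)|<\delta\}}\zeta H'(u_n)^2|\nabla u_n-\nabla T_k(u)|^p\le C\delta
\]
when $\supp H'\subset(-k,k)$. Hence $\nabla u_n\to\nabla u$ in measure, and the inequalities defining $\cA$ pass to the limit. The general case of both lemmas follows by approximation and Fatou's lemma.
\end{proof}

In the same way, if $u,v\in\cA(\sigma)$, and $S$ is convex, Lipschitz and $C^1$ with piecewise continuous $S''$, then
\begin{equation}\label{ent}
LS(w)+S''(w)\,b\cdot\nabla w\le C\|S'\|_\infty\,\sigma.
\end{equation}
In particular all $L(w-c)^\pm$ are Radon measures, bounded from above by $C\sigma$.

\begin{lemma}\label{camp}
There is $\eps_0=\eps_0(N,p,\alpha,\beta)>0$ with the following property. Let $r_0\le1\le k$. If $\osc(Q^k_{r_0}(X))\le k$ and $\sigma(Q^k_r(X))\le\eps_0kr^N$ for $r_1<r\le r_0$, then $\osc(Q^k_r(X))\le Ck$ for the same $r$.
\end{lemma}

\begin{proof}
If $\osc(Q)\le1$ and $\sigma(Q)\le\eps_0$, then Lemma \ref{comp} and (F1) give $\osc(Q^1_\lambda)\le C\lambda^\kappa+C_\lambda\eps_0^\kappa$. We choose $\lambda$, and then $\eps_0$, so that this is at most $1$, and we iterate.
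\end{proof}

For fixed $r_0$, the first assumption holds for large $k$, locally uniformly in $X$, because $\osc(Q^k_{r_0})^{p-1}\le Ck^{p-2}$. We define the \emph{concentration set}
\[
\Sigma=\Big\{X:\ \limsup_{r\to0}\frac{\sigma(Q^k_r(X))}{kr^N}>\eps_0\ \mbox{ for every }k\Big\}.
\]
The quotient is nonincreasing in $k$. By Vitali's lemma, for every $k$ a compact subset of $\Sigma$ is covered by finitely many arbitrarily small cylinders $Q^k_{r_i}$ with
\begin{equation}\label{cover}
\sum_ir_i^N\le C/k.
\end{equation}
In particular $|\Sigma|=0$.

\begin{lemma}\label{calc}
Let $u,v\in\cA(\sigma)$. Let $S$ be piecewise affine and constant near $\pm\infty$, with $S(0)=0$.
\begin{enumerate}
\item[i)] Locally there are bounded functions $Y^K\to S(w)$ with $\nabla Y^K\in L^p$, and fields $J^K\in L^{p'}$ with $J^K\to S'(w)b$ in $L^1$, such that $\lambda^K=Y^K_t-\dive J^K$ converges to $LS(w)$ in total variation. Moreover $J^K=0$ where $S(w)=0$ and $S'(w)b=0$.
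\item[ii)] $|LS(w)|(\Sigma)=0$.
\item[iii)] Let $Y_1=T_c(u)$, $J_1=a(X,\nabla Y_1)$, $Y_2=S(w)$, $J_2=S'(w)b$. If $\Phi$ is $C^2$, then
\[
\partial_t\Phi(Y)-\dive\sum_i\Phi_i(Y)J_i+\sum_{i,j}\Phi_{ij}(Y)J_i\cdot\nabla Y_j=g_1PY_1+g_2LS(w).
\]
Here $g_i$ lies between the infimum and the supremum of $\Phi_i$ on $[\inf Y_1,\sup Y_1]\times S(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi$ be smooth, even, nonincreasing on $\R^+$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Set $\phi_K=\phi(u/K)\phi(v/K)$, $Y^K=S(w)\phi_K$, and
\[
J^K=\phi_KS'(w)b+S(w)\big[\partial_u\phi_K\,a(X,\nabla u)+\partial_v\phi_K\,a(X,\nabla v)\big].
\]
Form the same expressions with approximations $u_n,v_n$ having bounded data $f_n,f_n'$, and with mollifications $S_n$ of $S$. The chain rule gives $\lambda^K_n=\phi_K(u_n,v_n)\lambda_n+e^K_n$, where
\[
\lambda_n=S_n'(w_n)(f_n-f_n')-S_n''(w_n)\,b_n\cdot\nabla w_n
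\]
is bounded in $L^1_{\rm loc}$ by \eqref{ent}. If $S'$ vanishes outside $(-c_0,c_0)$, then
\[
|e^K_n|\le\frac CK\Big(|f_n|+|f'_n|+\gamma_n^{p-1}|\nabla T_{2c_0}(w_n)|+\frac{\gamma_n^p}K\Big)\one_{\{|u_n|,|v_n|<2K\}}.
\]
On the last set $\int\gamma_n^p\le CK$, while $\int\gamma_n^{p-2}|\nabla T_{2c_0}(w_n)|^2\le C$. Hence $\|e^K_n\|_1\le CK^{-1/2}$. Along a subsequence, the weak limits of $\phi_K(u_n,v_n)|\lambda_n|$ exist for $K\in\mathbb N$. They increase with $K$ and are bounded, so they form a Cauchy sequence in total variation. Then so does $\lambda^K$, and i) follows.

For a compact $E\subset\Sigma$, let $\zeta_k$ be the maximum of standard cut-off functions of the cylinders in \eqref{cover}. Then $\zeta_k\to\one_E$ pointwise, and $\int(|\partial_t\zeta_k|+|\nabla\zeta_k|^p)\le C/k$. Thus $\lambda^K(E)=0$, which gives ii).

With $(Y^K,J^K)$ in place of $(Y_2,J_2)$, iii) follows by mollification. The bounds used for $e^K_n$ show that $J^K\cdot\nabla Y^K\to J_2\cdot\nabla Y_2$ in $L^1$. For large $K$, the errors in $J^K\cdot\nabla Y_1$ and $J_1\cdot\nabla Y^K$ have norm at most $CK^{-1}(K^{1/p'}+K^{1/p})$. So we can let $K\to\infty$.
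\end{proof}

\begin{prop}\label{off}
If $u,v\in\cA(\sigma)$ and $Pu\le Pv$, then $Lw^+\le0$ outside $\Sigma$.
\end{prop}

\begin{proof}
For $c\in\mathbb N$ let $\nu_c=L(w-c)^+$ and $\nu_c'=L(w+c)^-$. By Lemma \ref{calc} iii), $L(T_c(w))^+\le(LT_c(w))^+$. Since $LT_c(w)=Lw-\nu_c+\nu_c'$ and $Lw\le0$, we have
\begin{equation}\label{tails}
Lw^+\le2|\nu_c|+|\nu'_c|.
\end{equation}
Working locally, choose a finite measure $\tau\ge\sigma$ with respect to which all these measures have densities. Fix $k\in\mathbb N$. At $\tau$-a.e. $X$ there are radii $r\to0$ with $\tau(Q^k_{5r})\le C\tau(Q^k_{r/4})$. By Vitali's lemma, Lebesgue's differentiation theorem holds along such radii.

Let $X\notin\Sigma$ be such a point for all $k$. For some $k$, Lemma \ref{camp} applies with $r_1=0$, and so \eqref{loc} holds after rescaling $Q^k_r(X)$. Along a subsequence of the radii above, $\bar w$ has a limit in $[-\infty,+\infty]$. We test with $\eta$ and use \eqref{loc}. If the limit is $-\infty$, the density of $Lw^+$ at $X$ is zero. If it is $+\infty$, the density of $Lw^-\ge Lw^+$ is zero. If it is finite, the densities of $\nu_c$ and $\nu'_c$ are $O(c^{-1/N})$, and we conclude by \eqref{tails}.
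\end{proof}

\section{Blow-up at the concentration set}

\begin{lemma}\label{blow}
Let $u,v\in\cA(\sigma)$, $Pu\le Pv$, and $(Lw^+)^+(A)>0$. Let $k_j\to+\infty$, let $\mathfrak m_j\ge0$ be measures with bounded masses, and let $0\le\mathfrak p\in L^1$. Then, for a subsequence, there are $X_j\in A$, $r_j\to0$ and $c_j\in\R$ such that, rescaling $Q^{k_j}_{r_j}(X_j)$:
\begin{enumerate}
\item[i)] the measures $\mathfrak m_j$ stay locally bounded, and $\mathfrak p\,dX$ tends to zero;
\item[ii)] $u-c_j$, $v-c_j$ and $\sigma$ converge in $\R^{N+1}$, as in Lemma \ref{cpt}, to $\tilde u,\tilde v$ and $\tilde\sigma\ne0$, with a tangent field in place of $a$;
\item[iii)] there are constants $\theta>0$ and $\theta_1\le\theta_2$ such that, for all $c>0$,
\[
P\tilde u=\theta_1\tilde\sigma,\quad P\tilde v=\theta_2\tilde\sigma,\quad L\tilde w^+=\theta\tilde\sigma,\quad LT_c(\tilde w^\pm)\ge0.
\]
\end{enumerate}
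If $Pu=Pv$ then $\theta_1=\theta_2$, and if $Pu\ge0$ then $\theta_1\ge0$.
\end{lemma}

\begin{proof}
By Proposition \ref{off} and Lusin's theorem there is a compact $E\subset A\cap\Sigma$, with $\sigma(E)>0$, on which $Pu$, $Pv$ and $Lw^+$ have continuous densities with respect to $\sigma$, the last one positive. Let $e$ be the restriction of $\sigma+|Lw^+|+\mathfrak p\,dX$ to the complement of $E$. We have
\[
LT_c(w^\pm)=Lw^\pm-L(w\mp c)^\pm\ge-|Lw^+|-C\sigma.
\]
By Lemma \ref{calc} ii), it follows that
\begin{equation}\label{err}
LT_c(w^\pm)\ge-Ce\quad\mbox{for all }c>0.
\end{equation}
Let $e_j$ be the restriction of $e$ to the $k_j^{-1/(2N)}$-neighbourhood of $E$. Then $\|e_j\|\to0$, and $\mathfrak n_j=\mathfrak m_j+e_j/\|e_j\|$ has bounded mass (with $0/0=0$).

Fix a small $r_0$ and write $k=k_j$. For $X\in E$ let $r(X)$ be the supremum of the $r\le r_0$ such that $\sigma(Q^k_r(X))>\eps_0kr^N$. Then $0<r(X)\le Ck^{-1/N}$ and $\sigma(Q^k_{r(X)})\ge\eps_0kr(X)^N$. Vitali's lemma and the maximality of $r(X)$ give, for $1\le R\le k^{1/(3N)}$ and large $k$,
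\[
\sigma\big\{X\in E:\ \mathfrak n_j(Q^k_{Rr(X)}(X))>Mkr(X)^N\big\}\le CR^N/M.
\]
We take $M=M_0R^{N+2}$ and sum over the integers $R$. If $M_0$ is large, some $X_j\in E$ lies in none of these sets. With $r_j=r(X_j)$, the rescaled $\mathfrak m_j$ are locally bounded and the rescaled $e$ tend to zero. This gives i), since $|E|=0$.

The rescaled $\sigma$ have mass at least $\eps_0$ on $Q$ and at most $\eps_0R^N$ on $Q^1_R$, $R>1$. By Lemma \ref{camp}, the rescaled oscillations on $Q^1_R$ are bounded. After rescaling $Q^{k_j}_{4r_j}(X_j)$, both $\int\eta\,dLw^+$ and $\int\eta\,dLw^-$ are bounded from below by a positive constant. By \eqref{loc}, the rescaled $\bar w$ must then be bounded. Hence we can subtract the same constant from $u$ and $v$ and apply Lemma \ref{cpt}. Finally, iii) follows from the continuity of the densities and from \eqref{err}.
\end{proof}

The next lemma rules out any trace of cancellation between positive and negative masses.

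\begin{lemma}\label{super}
Let $a$ be a model field, $u\in\cA(\sigma)$ and $Pu\ge0$. Then $u$ is a supersolution.
\end{lemma}

\begin{proof}
Let $\hat a(\xi)=-a(-\xi)$, and let $\hat P$ be its operator. Suppose that $P\min(u,c)\ge0$ fails for some $c$. Then Lemma \ref{blow} applies to the pair $(c,u)$. The first function of the limit pair is a constant, which we may take to be zero. If $\tilde v$ is the second one, $T_1(\tilde v^+)$ and $T_1(\tilde v^-)$ are nonzero supersolutions in $\R^{N+1}$ for two model fields. By (F4) they are both positive on some cylinder, which is absurd.

It remains to show that $y=u^-$ is locally bounded. The measures $\hat P(y-K)^+$ are nonpositive and tend to zero as $K\to\infty$. Hence the positive part of $\hat PT_K(y)$ tends to zero locally in total variation. By the chain rule,
\[
\partial_tS(y)-\dive(S'(y)\hat a(\nabla y))+S''(y)\hat a(\nabla y)\cdot\nabla y\le0
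\]
for convex, increasing, Lipschitz $S$. By Lemmas \ref{comp} and \ref{cpt}, $y$ is locally in $L^\infty_tL^1_x$, and $(1+y)^{q-1}|\nabla y|^p\in L^1_{\rm loc}$ for $q<0$. Whenever the latter holds for some $q>-1$, the Sobolev inequality gives $y\in L_{\rm loc}^{p-1+q+p/N}$. By H\"older's inequality, $(1+y)^{q'}(y+|\nabla y|^{p-1})\in L^1_{\rm loc}$ for $q'\le q+\frac1N$. If $q'>0$, the choice $S'=\min(1+y,M)^{q'}$, $M\to\infty$, lets us replace $q$ with $q'$. After finitely many steps $\nabla y\in L^p_{\rm loc}$, and (F1) applies.
\end{proof}

We call $(u,v)$ a \emph{split pair} if, for a model field and a measure $\sigma\ne0$, the functions $u,v\in\cA(\sigma)$ are supersolutions in $\R^{N+1}$ and, for some $\theta>0$,
\begin{equation}\label{split}
Lw^+=Lw^-=\theta\sigma,\qquad LT_c(w^\pm)\ge0\quad\mbox{for all }c>0.
\end{equation}
Then $Pu=Pv$, and $\sigma$ is concentrated on $\Sigma$ by Proposition \ref{off}. We call the pair \emph{regular} if, in addition, $u,v\ge0$ and
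\[
\Lambda=\gamma^{\frac{p-2}2}\frac{|\nabla w|}{|w|}\one_{\{w\ne0\}}\in L^2_{\rm loc}(\{u+v>0\}).
\]
Both notions are symmetric in $u$ and $v$ and invariant under rescaling.

\begin{lemma}\label{reg}
Let $(u,v)$ be a split pair, $\sigma(A)>0$, and $0\le\mathfrak p\in L^1$. For a suitable sequence $k_j$, Lemma \ref{blow} holds with $c_j=0$, and the limit is a regular split pair.
\end{lemma}

\begin{proof}
We may suppose that $A$ is compact. Let $\zeta$ be a cut-off function equal to $1$ near $A$. Adding a constant, which does not affect the limit, we may suppose that $u,v\ge1$ near $\supp\zeta$. For $K\ge2$ we use Lemma \ref{calc} iii) with
\[
Y_1=T_K(u),\qquad Y_2=T_K(w^+),\qquad\Phi=Y_1\log\frac{1+K}{1+Y_2},
\]
and we test with $\zeta^2$. Since $\Phi_2\le0$ and $LT_K(w^+)\ge0$, the right hand side is at most $C\log K$. The terms containing $\Phi$ and $\Phi_1J_1$ are also $O(\log K)$. Moreover $\Phi_{11}=0$ and $\Phi_{22}=Y_1/(1+Y_2)^2$. By Young's inequality, the terms with $\Phi_2J_2$ and $\Phi_{12}$ are absorbed by the one with $\Phi_{22}$, up to
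\[
C\int u\gamma^{p-2}|\nabla\zeta|^2+C\int_{\{v<u<K\}}\zeta^2\frac{\gamma^p}u\le C\log K.
\]
Here we used the bound on truncations in Lemma \ref{cpt}. Exchanging $u$ and $v$, and setting $z=T_K(\max(u,v))$, we obtain
\[
\int_{\{|w|<K\}}\zeta^2z\,\frac{\gamma^{p-2}|\nabla w|^2}{(1+|w|)^2}\le C\log K.
\]
Let $\phi(r)=\min(r^2,\sqrt r)$. The sum of $k\phi(z/k)$ over the dyadic $k$ is at most $Cz$. So there is a dyadic $k\in[K^{1/3},K^{2/3}]$ such that
\[
\mathfrak m=\zeta^2\,k\,\phi(z/k)\,\frac{\gamma^{p-2}|\nabla w|^2}{(1+|w|)^2}\one_{\{|w|<K\}}
\]
has mass at most $C$. We apply Lemma \ref{blow} with these $k$ and $\mathfrak m$, as $K\to\infty$. In terms of $u_j,v_j$, the rescalings of $u,v$ with no constant subtracted, the rescaled $\mathfrak m$ is
\[
\phi\big(T_{K/k}(\max(u_j,v_j))\big)\frac{\gamma_j^{p-2}|\nabla w_j|^2}{(k^{-1}+|w_j|)^2}\one_{\{|w_j|<K/k\}}.
\]
The sequence $c_j/k_j$ is bounded from below, since $u_j\ge0$. If it had a subsequence tending to $+\infty$, Fatou's lemma would give $\nabla\tilde w=0$. Since $L\tilde w=0$, the function $\tilde w$ would be constant, contradicting $\tilde\sigma\ne0$. So we can take $c_j=0$. The limit is a split pair by Lemma \ref{super}, and it is regular by Fatou's lemma.
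\end{proof}

\section{Persistence of large values}

In this section $(u,v)$ is a regular split pair. We prove the following two results.

\begin{prop}\label{sign}
In every cylinder $B\times I\Subset\{u+v>0\}$, the set $\{w>0\}$ coincides a.e. with $F\times I$ for some $F\subset B$.
\end{prop}

\begin{prop}\label{pers}
Suppose that $u\ge1$ on $B_4\times[-\tau,0]$ for some $\tau>0$, and that $F\cap B_1$ and $B_1\setminus F$ have measure at least $c_0>0$. Then $u\ge c_1$ on $B_1\times(0,+\infty)$, with $c_1=c_1(N,p,\alpha,\beta,c_0)>0$.
\end{prop}

The support of $\sigma$ may contain the whole boundary of $F$. We begin by showing that $\sigma$ is nevertheless carried by cylinders with $\sum R_i^N$ small, outside of which $u$ and $v$ are regular. The constants in the next three lemmas may depend on $\theta$.

\begin{lemma}\label{empty}
There is $\delta>0$ such that $0\notin\Sigma$, provided that $\sigma(Q)\le\delta$ and one of the following holds:
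\begin{enumerate}
\item[i)] $\osc(Q)\le1$ and $|\bar w|\ge1/\delta$;
\item[ii)] $u$ and $v$ are within $\delta$, in $L^{p-1}(Q)$, of a function $c+e\cdot x$ with $|e|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) By \eqref{split} and \eqref{loc}, $\sigma(\frac14Q)\le C\delta^{1/N}\sigma(Q)$. By Lemma \ref{comp} and (F2), $\osc(Q_\lambda^{\sqrt\lambda})\le C\lambda+C_\lambda\delta^\kappa$, and the mean of $w$ on this cylinder differs from $\bar w$ by at most $C$. If $\lambda$ and then $\delta$ are small, the assumptions hold again after rescaling $Q^{\sqrt\lambda}_\lambda$. By iteration $\sigma(Q_r^{\sqrt r})\le Cr^{N+1/2}$, so that $0\notin\Sigma$.

ii) Let $\ell,\ell'$ be affine functions of $x$ with gradients within $\delta_0$ of $e$. Suppose that $m=\sigma(Q)$ and $E=\|u-\ell\|_{p-1}+\|v-\ell'\|_{p-1}$ are at most $\delta_0$. With the notation of Lemma \ref{comp}, (F2) gives $|\nabla h-e|+|\nabla h'-e|\le\delta_1$ in $\frac12Q$, where $\delta_1\to0$ with $\delta_0$. Thus $h-\ell$ and $h'-\ell'$ solve uniformly parabolic linear equations with H\"older coefficients. Schauder's estimates yield new affine functions, whose gradients have changed by at most $C(E+m^\kappa)$. After rescaling $Q^\lambda_\lambda$, for a fixed small $\lambda$, they satisfy
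\begin{equation}\label{exc}
E_{\rm new}\le E/2+Cm^\kappa.
\end{equation}

We claim that $m_{\rm new}\le m/2$ if $\delta_0$ is small. Let $A=\int_0^1Da(r\nabla h+(1-r)\nabla h')\,dr$ and $R=b-A\nabla w$. Fix $1<q<\frac{N+2}{N+1}$. By \eqref{ell} and \eqref{lip},
\[
|R|\le C\big(\delta_1d+d^q+d^{p-1}\one_{\{d>1\}}\big)\quad\mbox{in }\tfrac12Q.
\]
Since $|\nabla h|\ge\frac12$, \eqref{y1} gives $\int_{\frac12Q}|\nabla T_k(y/m)|^2\le Ck$, and likewise for $y'$. The proof of Lemma \ref{comp}, with exponent $2$, then gives $\|d\|_{L^q(\frac12Q)}\le Cm$. Using \eqref{y1} and \eqref{y2} with $k=\sqrt m$, we also have $\int_{\{d>1\}}d^{p-1}\le Cm^{1+\kappa}$. Therefore $\|R\|_1\le C(\delta_1+m^\kappa)m$.

Now $w_t-\dive(A\nabla w)=\dive R$, and $A$ is H\"older continuous and uniformly elliptic. By the linear theory, $w$ is within $C\|R\|_1$, in $L^1(\frac13Q)$, of a weak solution $W$ of the homogeneous linear equation. The same is true of $w^+$ and the subsolution $W^+$. Choose a test function $0\le\vp\in C_c(\frac13Q)$ with $\vp\ge1$ on $\frac14Q$ and with $\nabla\vp$ and $\vp_t+\dive(A\nabla\vp)$ bounded. For instance, solve $\vp_{0,t}+\dive(A\nabla\vp_0)=\eta_t+\dive(Da(e)\nabla\eta)$ backwards in $\frac12Q$ with zero data. Then $\vp_0$ is uniformly close to $\eta$, and we take a smooth function of $\vp_0$ which vanishes for $\vp_0\le\frac14$. We find
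\[
\theta\int\vp\,d\sigma=-\int w^+\big(\vp_t+\dive(A\nabla\vp)\big)+\int_{\{w>0\}}R\cdot\nabla\vp\le C\|R\|_1,
\]
which proves the claim. If $\delta$ is much smaller than $\delta_0$, the claim and \eqref{exc} can be iterated indefinitely. Hence $\sigma(Q^r_r)\le Cr^{N+1}$, and $0\notin\Sigma$.
\end{proof}

\begin{lemma}\label{lipd}
There are $\lambda,\eps_1\in(0,1)$ such that, if $0\in\supp\sigma$, $\osc(Q)\le1$ and $\sigma(Q)\le\eps_1$, then $\osc(Q^\lambda_\lambda)\le\lambda$.
\end{lemma}

\begin{proof}
Take a sequence of such pairs, with the same $\theta$ and with $\sigma_j(Q)\to0$. For a subsequence, $u_j-\bar u_j\to h$ and $v_j-\bar v_j\to h'$, which are weak solutions for a model field, and $\bar w_j\to c\in[-\infty,+\infty]$.

If $c+h(0)\ne h'(0)$, choose $k$ small and then $r$ small. For large $j$, Lemma \ref{empty} i) applies in $Q^k_r(X)$ for all $X$ near $0$. Then $\sigma_j$ vanishes near $0$, which is excluded. So $c+h(0)=h'(0)$. By the limit of \eqref{split}, $\max(c+h,h')$ is a weak solution, hence $C^1$ in $x$. Thus $\nabla h(0)=\nabla h'(0)=\xi$. If $\xi\neq0$, Lemma \ref{empty} ii) applies in $Q_r^{|\xi|r}(X)$ and gives the same contradiction. So $\xi=0$.

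By (F2) and the equation, the oscillations of $h$ and $h'$ on $Q^\lambda_\lambda$ are at most $C\lambda^{1+\kappa}$, with $C$ independent of the sequence. It is enough to fix $\lambda$ with $C\lambda^\kappa\le\frac12$.
\end{proof}

Fix $D=B\times I\Subset\{u+v>0\}$. For $G>0$ let $\Pi_r(X)=Q^{Gr}_r(X)$. These cylinders are the balls of the metric $\max(|x|,(G^{p-2}|t|)^{1/2})$.

\begin{lemma}\label{cells}
There is $r_0>0$ such that, for all large $G$, there are at most countably many points $X_i$ and radii $R_1\ge R_2\ge\dots$ with the following properties, where $\cG=D\setminus\bigcup_i\Pi_{20R_i}(X_i)$:
\begin{enumerate}
\item[i)] $\sum_iR_i^N\to0$ as $G\to\infty$, and $\sigma(\cG)=0$;
\item[ii)] $\osc(\Pi_r(X))\le CGr$ for $r\le r_0$, if $X\in\cG$, or if $X=X_i$ and $r\ge R_i$;
\item[iii)] $\gamma\le CG$ a.e. on $\cG$, and $\gamma^{p-1}$ has mean at most $CG^{p-1}$ on each $\Pi_{20R_i}(X_i)$.
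\end{enumerate}
\end{lemma}

\begin{proof}
Take $r_0$ small compared with the distance of $D$ from $\{u+v=0\}$. For $X\in\supp\sigma$ within distance $r_0$ of $D$, let $R(X)\ge0$ be the supremum of the $r\le r_0$ such that $\sigma(\Pi_r(X))>\eps_1Gr^{N+1}$. Then $R(X)\le CG^{-1/(N+1)}$, and $R(X)>0$ on $\Sigma$. Iterating Lemma \ref{lipd}, we get
\begin{equation}\label{oscX}
\osc(\Pi_r(X))\le CGr\quad\mbox{for }R(X)\le r\le r_0.
\end{equation}
By Vitali's lemma there are disjoint cylinders $\Pi_{4R_i}(X_i)$, with $R_i=R(X_i)$, such that each $X$ with $R(X)>0$ lies in some $\Pi_{12R_i}(X_i)$ with $R(X)\le2R_i$.

Rescale $\Pi_{4R_i}(X_i)$. Then $\osc(Q)\le C$, $\sigma(Q)\le\eps_1$ and $\sigma(\frac14Q)\ge4^{-N-1}\eps_1$. By \eqref{loc} and \eqref{split}, $|\bar w|\le C$. It follows that $\int_Q\Lambda^2\ge1/C$. Otherwise Lemma \ref{cpt} would give a limit with $\nabla w=0$, $Lw=0$ and $Lw^+\ne0$. Scaling back,
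\[
R_i^N\le C\int_{\Pi_{4R_i}(X_i)}\Lambda^2.
\]
So $\sum R_i^N$ is bounded, and the measure of the union of these cylinders tends to zero. The same inequality then gives i).

Let $Y\in\cG$, and let $X$ be a nearest point of $\supp\sigma$, at distance $d$. If $d<r_0/4$, then $d\ge4R(X)$, and \eqref{oscX} gives ii) for $r\ge d$. For smaller $r$, and in the case $d\ge r_0/4$, we use (F2) in a cylinder free of $\sigma$. Finally, iii) follows from ii) at Lebesgue points of the gradients, and from Lemma \ref{cpt} on $\Pi_{40R_i}(X_i)$.
\end{proof}

By ii) and (F1), $u\ge\bar u-CGr$ on $\Pi_{r/4}(X)$, where $\bar u$ is the mean on a cylinder $\Pi_r(X)$ as in ii). Hence, on $\cG$, the function $u$ is the limit of its means and is Lipschitz continuous for the parabolic metric. The same is true of $v$.

\begin{lemma}\label{frozen}
Proposition \ref{sign} holds. Moreover, fix a large $G$ and a direction $e$. For almost every line parallel to $e$, and every point $x_0\in B$ of the essential boundary of $F$ in this line, the set
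\[
\Big\{u(x_0,t):\ (x_0,t)\in D\setminus\bigcup_i\Pi_{50R_i}(X_i)\Big\}
\]
has Lebesgue measure zero.
\end{lemma}

\begin{proof}
We rescale so that $G=1$. Constants may now depend on $G$. Let $\eta_i$ be the function of the distance from $X_i$ which is $0$ on $\Pi_{20R_i}(X_i)$, is $1$ outside $\Pi_{40R_i}(X_i)$, and is affine in between. Let $\zeta_n=\min_{i\le n}\eta_i$ and $\zeta=\inf_i\eta_i$. Then
\[
|\nabla\zeta_n|^2+|\partial_t\zeta_n|\le C\min(\Theta,R_n^{-2}),\qquad\Theta=\sum_iR_i^{-2}\one_{\Pi_{40R_i}(X_i)}\in L^1.
\]

\emph{Step 1: second derivatives.} Let $V=|\nabla u|^{\frac{p-2}2}\nabla u$. A subscript $h$ denotes translation by a small $h\in\R^N$. Let $y=u_h-u$, and choose $c=C|h|$ such that $|y|<c$ on $\cG'=\cG\cap(\cG-h)$. We apply \eqref{ent} to $(u_h,u)$, with $S'=T_c$ and $S(0)=0$. We test with $\xi^2$, where $\xi=\vp\,\zeta_n\,(\zeta_n)_h$ and $\vp\in C^\infty_c(D)$. Writing $\hat b=a(\nabla u_h)-a(\nabla u)$, we get
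\[
\int_{\{|y|<c\}}\xi^2\,\hat b\cdot\nabla y\le Cc\int\xi^2d(\sigma+\sigma_h)+\int S(y)|\partial_t\xi^2|+c\int|\hat b||\nabla\xi^2|.
\]
The first term on the right tends to zero as $n\to\infty$, since $\sigma(\cG)=0$. So do the parts of the other two outside $\cG'$. Indeed, only the cylinders with $i>n$ are involved there. The bounded parts of $y$ and $\hat b$ are handled by dominated convergence. By Lemma \ref{cells}, the remaining parts contribute at most
\begin{equation}\label{tail}
C\sum_{i>n}\big(R_n^{-2}R_i^{N+3}+R_n^{-1}R_i^{N+2}\big)\to0.
\end{equation}
On $\cG'$ the gradients are bounded, so that $|\hat b|^2+|V_h-V|^2\le C\,\hat b\cdot\nabla y$, and $S(y)\le c^2$. Young's inequality gives $\int(\vp\zeta\zeta_h)^2|V_h-V|^2\le C|h|^2$. Since
\[
|(\zeta^2V)_h-\zeta^2V|\le\zeta\zeta_h|V_h-V|+C|\zeta_h-\zeta|,
\]
we conclude that $\nabla(\zeta^2V)\in L^2_{\rm loc}(D)$.

Thus, on $\{\zeta>\frac18\}$, the field $V$ agrees with a bounded field whose gradient is in $L^2_{\rm loc}$. This defines $\nabla V$ and $\dot u=\dive a(\nabla u)$ a.e. on that set, and $|\dot u|\le C\gamma^{\frac{p-2}2}|\nabla V|$. Let $\phi$ be smooth, zero on $[0,\frac18]$ and one on $[\frac14,1]$. We multiply the equation for $u$ by $\phi(\zeta_n)$ and let $n\to\infty$, using \eqref{tail} again. We obtain
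\[
\partial_t(\phi(\zeta)u)=\phi(\zeta)\dot u+u\,\partial_t\phi(\zeta).
\]
So, on $\{\zeta>\frac14\}$, the function $u$ agrees with a bounded $W^{1,1}_{\rm loc}(D)$ function whose time derivative there is $\dot u$. All this applies to $v$ as well, with a field $V'$. We write $\mathbf V=(V,V')$ and $\dot w=\dot u-\dot v$.

\emph{Step 2: two identities.} Let $\vartheta=(2\zeta-1)^+$ and $\vartheta'=T_1((4\zeta-1)^+)$. Let $f\in W^{1,1}$ be bounded and compactly supported in $D$, with $\nabla f\in L^2$ and $f=0$ on $\{\vartheta=0\}$. Then
\begin{equation}\label{jac}
\int\big(f_t\,\partial_eu-\dot u\,\partial_ef\big)=0.
\end{equation}
To see this, integrate by parts in time:
\[
\int\partial_t(f\vartheta'_h)(u_h-u)=-\int\dot u\,(f_{-h}\vartheta'-f\vartheta'_h).
\]
Take $h$ parallel to $e$, divide by $|h|$ and let $h\to0$. On the left $|u_h-u|\le C|h|$ and $\partial_t(f\vartheta'_h)\to f_t$ in $L^1$. On the right the quotient of the bracket tends to $-\partial_ef$ in $L^2$.

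Let $\chi_\delta=\chi(w/\delta)$, with $\chi$ smooth, zero on $(-\infty,\frac12]$ and one on $[1,+\infty)$. We use \eqref{jac} with $f=\chi_\delta\vartheta\vp$. The derivatives of $\chi_\delta$ contribute
\begin{equation}\label{layer}
\int\vartheta\vp\,\delta^{-1}\chi'(w/\delta)\,\big(\dot w\,\partial_eu-\dot u\,\partial_ew\big).
\end{equation}
Where $\mathbf V\ne0$, put $\lambda=|V|^2/|\mathbf V|^2$ and $\Xi=\lambda\,\partial_eu+(1-\lambda)\partial_ev$. Then
\[
\dot w\,\partial_eu-\dot u\,\partial_ew=\Xi\,\dive b-\big(\lambda\dot u+(1-\lambda)\dot v\big)\partial_ew.
\]
As a function of $\mathbf V\neq0$, $\Xi$ is $C^1$ and homogeneous of degree $2/p$, so that $|\nabla\Xi|\le C\gamma^{1-p/2}|\nabla\mathbf V|$. Also, $\Xi b$ is a $C^1$ function of $\mathbf V$ which vanishes to second order at $0$. Hence, a.e. on $\{\vartheta>0\}$,
\[
\dot w\,\partial_eu-\dot u\,\partial_ew=\dive(\Xi b)+O\big(\gamma^{\frac{p-2}2}|\nabla w||\nabla\mathbf V|\big).
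\]
After an integration by parts, \eqref{layer} is at most
\[
C\int_{\{0<w<\delta,\ \vartheta>0\}\cap\supp\vp}\big(\Lambda^2+\Lambda|\nabla(\vartheta\vp)|+\Lambda|\nabla\mathbf V|\big)
\]
in absolute value, and this tends to zero with $\delta$. In the same way, $\int\vartheta\vp\,\delta^{-1}\chi'(w/\delta)\dot w\to0$. We have proved that
\begin{gather}
\int_{\{w>0\}}\partial_t(\vartheta\vp)=0,\label{N1}\\
\int_{\{w>0\}}\big[\partial_t(\vartheta\vp)\,\partial_eu-\dot u\,\partial_e(\vartheta\vp)\big]=0.\label{N2}
\end{gather}
In the original variables, $\|1-\vartheta\|_1+\|\partial_t\vartheta\|_1\le C\sum R_i^N$ with $C$ independent of $G$. Letting $G\to\infty$ in \eqref{N1} proves Proposition \ref{sign}.

\emph{Step 3: the interface.} For $\psi\in C_c^\infty(I)$ let $g_\psi(x)=\int\vartheta\dot u\,\psi\,dt$. By \eqref{jac} and \eqref{N2}, both $g_\psi$ and $\one_Fg_\psi$ have a locally integrable derivative in the direction $e$. So both have continuous representatives on a.e. line, and therefore
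\begin{equation}\label{gzero}
g_\psi(x_0)=0.
\end{equation}
This holds simultaneously for any given countable family of functions $\psi$.

Let $Z$ be an extension of $u|_\cG$ which is Lipschitz continuous for the parabolic metric. Write $\overline{\Pi_{40R_i}(X_i)}=B_i\times I_i$. Almost every $x$ lies in finitely many $B_i$. For such $x$ and $0<\lambda<1$, the set $\{\vartheta(x,\cdot)\le\lambda\}$ is a union of intervals, at most one for each $i$ with $x\in B_i$. The $i$-th interval lies in $I_i$, where $Z(x,\cdot)$ oscillates by at most $CR_i$. Elsewhere $Z_t=\dot u$. Integrating in $\lambda$, we get
\[
\Big|Z(x,t')-Z(x,t)-\int_t^{t'}\vartheta\dot u\Big|\le C\sum\{R_i:\ x\in B_i,\ I_i\cap[t,t']\ne\emptyset\}.
\]
For a.e. line, the sum of the $R_i$ such that $B_i$ meets the line is finite, since its integral over the lines is at most $C\sum R_i^N$. We average the last inequality over $t$ and $t'$ in small intervals, let $x\to x_0$ along the line, use \eqref{gzero}, and then shrink the intervals. The result is
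\[
|Z(x_0,t')-Z(x_0,t)|\le C\sum\{R_i:\ x_0\in B_i,\ I_i\cap[t,t']\ne\emptyset\}.
\]
Consider only the indices with $x_0\in B_i$, and remove from $I$ the intervals $I_i$ with $i\le n$. Finitely many intervals remain. Each $I_i$ with $i>n$ meets at most two of them, because the lengths are nonincreasing. So their image under $Z(x_0,\cdot)$ has measure at most $C\sum_{i>n}R_i$, which tends to zero.
\end{proof}

Thus $u$ can decrease on the interface only inside the cylinders $\Pi_{50R_i}(X_i)$. The obvious bound for the total loss is $G\sum R_i^N$, which need not be small. We remove the factor $G$ by using that $u$ is a supersolution.

\begin{proof}[Proof of Proposition \ref{pers}]
Fix $t_*>0$. By (F4) we can take $D=B_3\times(-\tau,t_*+1)$. Integrating over $(F\cap B_1)\times(B_1\setminus F)$ in polar coordinates, we find a direction $e$ and a set of lines parallel to $e$, of measure at least $c_0^2/C$, which meet both sets in positive length. On each of these lines we choose measurably a point of $B_1$ in the essential boundary of $F$. Let $\rho$ be the image of the Lebesgue measure of the lines under this choice. Then $c_0^2/C\le\rho(B_1)\le C$. Taking traces along the lines, we have
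\begin{equation}\label{trace}
\int|\psi|\,d\rho\le\int|\nabla\psi|\quad\mbox{for }\psi\in W^{1,p}_0(B_3).
\end{equation}

\emph{Step 1: a family of barriers.} Let $o(x,t)=\min_{0\le t'\le t}T_1(u(x,t'))$. Since $Da$ is symmetric, $a=\nabla H$ with $H$ strictly convex and $H(0)=0$. For $M>0$ let $\psi^t$ minimize
\[
\mathcal E_t(\psi)=\int_{B_3}H(\nabla\psi)+M\int(o(\cdot,t)-\psi)^+d\rho
\]
in $W_0^{1,p}(B_3)$, and let $\psi^t=\psi^0$ for $t<0$. The minimum is at most $C$, independently of $M$, as we see by using a cut-off function of $B_1$. Comparing with maxima and minima, we find that $0\le\psi^t\le1$ and that $\psi^t$ is nonincreasing in $t$. Moreover
\[
-\dive a(\nabla\psi^t)=Mg\rho,\qquad0\le g\le\one_{\{\psi^t\le o(\cdot,t)\}}.
\]
The right hand side is the derivative along $e$ of a function bounded by $M$. Therefore $\nabla\psi^t$ is locally in BMO, with a bound $C_M$. Indeed, as in \cite{DM}, on every ball it is within $C_M$ in mean of the gradient of a solution of $\dive a(\nabla\psi)=0$, and the mean oscillation of such gradients decays like a power of the radius \cite{Lb}. In particular the $\psi^t$ are equicontinuous. Also, for $x_1\in B_{3/2}$ and small $R$ there is an affine function $\ell$, with $|\nabla\ell|\le C_M|\log R|$, such that
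\begin{equation}\label{zyg}
|\psi^t-\ell|\le C_MR\big(1+|x-x_1|^2/R^2\big)^{p'/2}\quad\mbox{in }B_2.
\end{equation}
By lower semicontinuity, the trace of $T_1(u(\cdot,t'))$ is at least $o(\cdot,t)$ for a.e. $t'\le t$. Hence $(\psi^t-u)^+$ vanishes $g\rho\otimes dt'$-a.e. Using it as a test function, and then (F3), we obtain
\begin{equation}\label{below}
u\ge\psi^t\quad\mbox{in }B_3\times(-\tau,t].
\end{equation}

\emph{Step 2: the loss in one cylinder.} Let $G$ be large compared with $M$. Let $R=50R_i$, suppose that $\Pi_R(X_i)$ meets $B_1\times[0,t_*]$, and let $t_i$ be its initial time. We claim that
\begin{equation}\label{loss}
u\ge\psi^{t_i}-C_MR\quad\mbox{in }\Pi_R(X_i),
\end{equation}
with $C_M$ independent of $G$. Take $\ell$ as in \eqref{zyg}, for $t=t_i$ and $x_1=x_i$.

On a fixed fraction of $\Pi_{4R}(X_i)$ we have $t<t_i$ and $\ell\ge\ell(x_i)+2R|\nabla\ell|$. By \eqref{below}, Lemma \ref{cells} ii) and the remark following that lemma, $u\ge\ell(x_i)+2R|\nabla\ell|-CGR$ in $\Pi_R(X_i)$. This proves \eqref{loss} if $|\nabla\ell|\ge CG$. Otherwise consider
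\[
\ell(x)-C_MR\big(1+|x-x_i|^2/R^2\big)^{p'/2}-C_M'G^{p-2}\,\frac{t-t_i}R.
\]
Since $(p'-1)(p-2)+p'-2=0$, this is a subsolution if $C'_M$ is large. It lies below $u$ on $B_2\times\{t_i\}$, and it is negative on $\partial B_2$ because $R$ is small. So it lies below $u$ for $t\ge t_i$. As $t-t_i\le2G^{2-p}R^2$ in $\Pi_R(X_i)$, \eqref{loss} follows.

\emph{Step 3: the total loss.} We estimate the $\rho\otimes dc$ measure of the set of pairs $(x,c)$ with $o(x,t_*)<c<1$. Let $\hat t=\hat t(x,c)>0$ be the first time at which $u(x,\cdot)\le c$.

First consider the pairs such that $c>\psi^t(x)$ for some $t<\hat t$. For $0\le t<t'$, using $\psi^t$ as a competitor for $\mathcal E_{t'}$, we have
\[
M(\rho\otimes dc)\{t<\hat t\le t',\ c>\psi^t(x)\}\le\min\mathcal E_t-\min\mathcal E_{t'}.
\]
Summing over finer and finer partitions of $[0,t_*]$, and using the monotonicity of $\psi^t$, we see that these pairs have measure at most $C/M$.

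For all the other pairs, $c\le\psi^t(x)$ for every $t<\hat t$. By \eqref{below}, equicontinuity and (F3), $u(x,\hat t)=c$. The pairs for which $(x,\hat t)$ is in no $\Pi_{50R_i}(X_i)$ form a null set, by Lemma \ref{frozen}. If $(x,\hat t)\in\Pi_{50R_i}(X_i)$, then $\psi^{t_i}(x)-C_MR_i\le c\le\psi^{t_i}(x)$ by \eqref{loss}. Since $\rho(B_r(x))\le Cr^{N-1}$, we conclude that
\[
\int(1-o(\cdot,t_*))\,d\rho\le\frac CM+C_M\sum_iR_i^N.
\]
We let first $G\to\infty$ and then $M\to\infty$, and find $o(\cdot,t_*)=1$ $\rho$-a.e.

Now fix $M$ so large that $\int\psi^{t_*}d\rho\ge\rho(B_1)/2$. By \eqref{trace}, the energy of $\psi^{t_*}$ is bounded from below in terms of $c_0$. Since $\psi^{t_*}\le1$, so is the mass of $Mg\rho$. This mass is at most $C(\inf_{B_1}\psi^{t_*})^{p-1}$, by the weak Harnack inequality (see \cite{KMa}). Hence $\psi^{t_*}\ge c_1$ on $B_1$. We conclude by \eqref{below}, since $t_*$ is arbitrary.
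\end{proof}

\section{Non existence of split pairs}

\begin{theo}\label{nonex}
There is no split pair if $p\le4$, or if $p>N$, or if the model field is positively homogeneous of degree $p-1$.
\end{theo}

\begin{proof}
By Lemma \ref{reg}, it is enough to exclude a regular split pair $(u,v)$. Choose a cylinder $D_0=B\times(-t_0,t_0)$ with $\sigma(D_0)>0$. By (F4) we may enlarge $t_0$ so that $u>0$ on $3B\times[t_0,+\infty)$. Let
\[
u_*(x)=\min_{t_0\le t\le t_0+1}u(x,t).
\]

\emph{Step 1: a consequence of persistence.} Consider any blow-up $(\tilde u,\tilde v)$ given by Lemma \ref{reg}, with $A$ a compact subset of $D_0$. We claim that there are a cylinder $B_R\times J$ and $c>0$ such that:
\begin{enumerate}
\item[a)] $\tilde u,\tilde v\ge c$ on $B_R\times J$, and $\tilde w(\cdot,t)$ takes both signs on sets of positive measure in $B_R$, for a.e. $t\in J$;
\item[b)] $u_*\ge ck_j$ on $B_{Rr_j}(x_j)$ for large $j$.
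\end{enumerate}
Indeed, $\tilde w^+$ and $\tilde w^-$ are nonzero. By (F4) and Proposition \ref{sign}, $\tilde w(x,\cdot)$ keeps its sign once it is nonzero. Moreover $\tilde u$ and $\tilde v$ are positive on $B_{5R}$ at all large times. This gives a). By (F2), the rescaled $u$ are bounded from below by a positive constant on $B_{4R}\times J$. By a.e. convergence, the rescaled sets $\{w>0\}$ and $\{w<0\}$ each fill a fixed fraction of $B_R\times J$. So b) follows from Proposition \ref{pers}.

\emph{Step 2: the case $p>N$.} Let $O_k$ be the interior of $\{u_*\ge k\}\cap 2B$, and let
\[
\vp_k=\frac1k\int_{t_0}^{t_0+1}T_k(u)\,dt.
\]
Then $\vp_k=1$ on $O_k$, and $\vp_k\to0$ in $W^{1,p}(2B)$ by the bound on truncations. If $p>N$, the set $O_k$ is empty for large $k$, contradicting b).

\emph{Step 3: the case $p\le4$.} Let $F\subset2B$ be given by Proposition \ref{sign} for $t\ge t_0$. At all times, $w\le0$ a.e. outside $F$ and $w\ge0$ a.e. in $F$. With $\chi_\delta$ as in Lemma \ref{frozen},
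\[
|{\rm curl}(\chi_\delta\nabla T_k(u))|\le C\,\one_{\{0<w<\delta\}}\,\Lambda\,|\nabla T_k(u)|^{\frac{4-p}2}.
\]
This tends to zero in $L^1(2B\times(t_0,t_0+1))$ with $\delta$. Hence $\one_F\nabla\vp_k$ is a gradient. So $\vp_k=y_k+y'_k$, where $\nabla y_k=0$ in $F$, $\nabla y_k'=0$ outside $F$, and both tend to zero in $W^{1,p}(2B)$. On each component of $O_k$ both functions are constant, and one of them is at least $\frac12$.

Let $\psi_k=T_1((4y_k-1)^+)$. We claim that
\[
\nu_k=\partial_t(\psi_kw^+)-\dive(\psi_k\one_{\{w>0\}}b)\ge0.
\]
Use Lemma \ref{calc} i) with $S(r)=T_c(r^+)$. Since $J^K\cdot\nabla\psi_k=0$, a mollification of $\psi_k$ gives $\partial_t(\psi_kY^K)-\dive(\psi_kJ^K)\ge-(\lambda^K)^-$. We let $K\to\infty$, use \eqref{split}, and let $c\to\infty$. This proves the claim.

Now $\nu_k\to0$ in distributions, and $\nu_k=\theta\sigma$ over the components of $O_k$ where $y_k\ge\frac12$. The other components are treated with $y_k'$ and $w^-$. Therefore $\sigma(D_0\cap(O_k\times\R))\to0$. So, for some $k$, we can choose $A$ disjoint from $O_k\times\R$, contradicting b).

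\emph{Step 4: the homogeneous case.} Let $\phi_n\ge0$ be Lipschitz functions with compact support in $2B$ which increase to $u_*$. Let $U_n\in W^{1,p}_0(2B)$ solve the stationary obstacle problem for $a$ with obstacle $\phi_n$. The $U_n$ form an increasing sequence of bounded continuous supersolutions, and $U_n$ is a solution where $U_n>\phi_n$ (see \cite{HKM}). For $t_0<t<t_0+1$, the function $y=(U_n-u)^+$ vanishes on the contact set. Using it as a test function, we get
\[
\frac d{dt}\|y\|_2^2\le-C^{-1}\|y\|_2^p.
\]
Since $p>2$, $\|y(t)\|_2\le C$ for $t\ge t_0+\frac12$, independently of $n$. Thus $U_n$ is bounded in $L^1$. Being nonnegative supersolutions, the $U_n$ have gradients bounded in $L^{p-1}_{\rm loc}$.

Fix $K>1$, and write $U=1+U_n$ and $h=\min((1+u)/U,K)$. Let $\zeta\ge0$ be a cut-off function equal to $1$ on $D_0$. We test the inequality for a high truncation of $u$ with $\zeta\log(K/h)$, and the inequality for $U$ with $\zeta h^{p-1}/(p-1)$. Since $U$ does not depend on $t$,
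\[
u_t\log(K/h)=\partial_t\Big(U\int_0^h\log(K/r)\,dr\Big).
\]
Adding the two inequalities, and using $h^{p-1}a(\nabla U)=a(h\nabla U)$, we find
\begin{multline*}
\int\frac\zeta h\,\big[a(\nabla u)-a(h\nabla U)\big]\cdot\nabla h\\
\le C_K\int_{\supp\zeta}\big(U+|\nabla u|^{p-1}\log(KU)+|\nabla U|^{p-1}\big)\le C_K.
\end{multline*}
On $\{h<K\}$ we have $\nabla u-h\nabla U=U\nabla h$. Therefore
\begin{equation}\label{picone}
\int_{D_0\cap\{1+u<KU\}}(1+u)^{p-1}\Big|\nabla\log\frac{1+u}U\Big|^p\le C_K.
\end{equation}
The same holds for $v$, with the same $U$. We subtract the two gradients and let $n\to\infty$. It follows that
\[
\mathfrak p_K=(1+\min(u,v))^{p-1}\Big|\nabla\log\frac{1+u}{1+v}\Big|^p\,\one_{D_0\cap\{1+\max(u,v)<Ku_*\}}
\]
is integrable. We apply Lemma \ref{reg} with $\mathfrak p=\sum_{K\ge2}\eps_K\mathfrak p_K$, where $\eps_K>0$ are small. By b) and Fatou's lemma, $\nabla\log(\tilde u/\tilde v)=0$ a.e. in $B_R\times J$. This contradicts a).
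\end{proof}

\section{Uniqueness and stability of the solution}

\begin{proof}[Proof of Theorem \ref{kato}]
Suppose that $(Lw^+)^+\ne0$. Lemma \ref{blow} gives a pair for a tangent field, with $\theta_1=\theta_2$. Replacing $(\tilde u,\tilde v)$ with $(-\tilde v,-\tilde u)$, and the field $a$ with $-a(-\,\cdot)$, we may suppose that $\theta_1\ge0$. By Lemma \ref{super} this is a split pair, which contradicts Theorem \ref{nonex} and \eqref{H}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f_n$ and $f_n'$ approximate $\mu$, and let $u_n$ and $v_n$ be the corresponding solutions, extended by zero to $\R^N\times(-\infty,T)$. The estimates for $y$ in Lemma \ref{comp} bound them in $L^q(0,T;W^{1,q}_0(\Omega))$ for all $q<p-\frac N{N+1}$. For a subsequence, $|f_n|+|f_n'|\rightharpoonup\sigma$, and $\sigma$ does not charge the lateral boundary. By Lemma \ref{cpt} and Vitali's theorem, $u_n$ and $v_n$ converge in these spaces to distributional solutions $u,v\in\cA(\sigma)$ of \eqref{P}.

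Let $0\le\vp\in C_c^\infty(\R^N\times(-\infty,T))$. The function $\vp\,T_\delta(w_n^+)/\delta$ is an admissible test function, even if $\vp$ does not vanish on $\partial\Omega$. Letting $\delta\to0$ and $n\to\infty$, we get $Lw^+\le\sigma$ in $\R^N\times(-\infty,T)$. So the positive part of $Lw^+$ is concentrated in $\Omega\times(-\infty,T)$, where it vanishes by Theorem \ref{kato}. Testing with functions of $t$ alone, we see that $\int w^+(t)$ is nonincreasing. It is zero for $t<0$, and so $u\le v$. By symmetry $u=v$.

Hence the whole sequence converges, to a limit $\cS(\mu)$ which depends only on $\mu$. Approximations exist: restrict $\mu$ to compact subsets of $\Omega$, and mollify forward in time. This procedure is linear and preserves order, so that \eqref{contr} follows from the same inequality for bounded data. The continuity of $\cS$ follows by a diagonal argument.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ren}]
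Let $\mu_k=PT_k(u)$, and let $v_n$ be the solutions with bounded data $f_n$ approximating $\mu_k$. By the chain rule, $T_k(u)\in\cA(|\mu_k|)$. After a mollification in time, the test functions of the previous proof can be used for the pair $(T_k(u),v_n)$. They give $Lw^\pm\le|\mu_k|+|f_n|$ in $\R^N\times(-\infty,T)$. The same argument then shows that $T_k(u)=\cS(\mu_k)$. Letting $k\to\infty$, we obtain $u=\cS(\mu)$ by Theorem \ref{main}.
\end{proof}

\end{document}
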